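# Density of states of a disorder-broadened Landau level: Analyticity and a uniformly convergent continued-fraction scheme for every correlation length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the averaged density of states of the lowest Landau level in a Gaussian random potential with Gaussian covariance. We prove that it is analytic in a strip around the whole real axis, band centre included, with bounds independent of the correlation length. As a consequence, the continued-fraction approximant of order $J$ due to Böhm, Broderix and Leschke has, after an explicit filtering, an error $O(e^{-c\sqrt J})$, uniformly in the energy and in the correlation length. This extends Wegner's white-noise solution to an exact limit formula for all correlation lengths. We also prove that the density is strictly positive and that, at each energy, the unfiltered approximants converge along a set of orders of density one. The proof of analyticity rests on Jones' travelling-salesman theorem and needs neither localization nor a small parameter. It also covers higher Landau levels and the two-dimensional Anderson model with Gaussian disorder of any strength.

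---

Disorder spreads each Landau level of a two-dimensional electron gas into a band. The shape of this band governs the equilibrium properties of the gas in the quantum Hall regime [1]. It is therefore desirable to determine that shape with a controlled error.

The standard one-electron model is the operator $K+V$ on $L^2(\mathbb R^2)$. Here $K$ is the Landau Hamiltonian with magnetic length $l$, and $V$ is a Gaussian random field with

$$\overline{V(x)}=0,\qquad \overline{V(x)V(x')}=C(x-x'):=\sigma^2e^{-|x-x'|^2/2\lambda^2}. \tag{1}$$

Bars indicate disorder averages. At high fields one keeps only $PVP$, where $P$ projects onto the lowest Landau level $\varepsilon_0$.

Wegner [2] found the averaged density of states $\varrho$ of this restriction in the white-noise limit. For $0<\lambda<\infty$, Böhm, Broderix and Leschke [3] built continued-fraction approximants from finitely many exact moments, and inferred their convergence from the first nine orders. Later work includes a solvable long-range variant [4], gradient and high-field expansions [5], and a proof that $\varrho$ exists and is bounded [6]. To our knowledge, neither the convergence of the approximants nor even the continuity of $\varrho$ has been proved. General error bounds for terminated continued fractions [7] assume information on the high-order coefficients which is not available here. The usual proofs of smoothness in more than one dimension need strong disorder or localization [8,9], whereas the localization length is expected to diverge at the centre of a Landau band.

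This Letter has two aims. The first is to prove that $\varrho$ is analytic at every energy. The second is to deduce that the data used in [3] determine $\varrho$ up to an error which decays faster than any power of the order, uniformly in $\lambda$.

We put $a:=\lambda^2/l^2\in(0,\infty)$ and $\sigma_0:=\sigma(1+1/a)^{-1/2}$. As in [3], we write $\varrho(\varepsilon)=(2\pi l^2\sigma_0)^{-1}W(a,(\varepsilon-\varepsilon_0)/\sigma_0)$, and we often omit the argument $a$. We choose units in which $l^2+\lambda^2=1$ and $\sigma_0=1$. Then

$$C(x)=\lambda^{-2}e^{-|x|^2/2\lambda^2}=\int\frac{d^2k}{2\pi}\,e^{-\lambda^2k^2/2}\,e^{ik\cdot x}. \tag{2}$$

Convolution with $C$, also denoted by $C$, has norm $2\pi$ for every $a$.

We use two published facts about the model. First [6, Proposition 1 and Theorem 1], $PVP$ is almost surely essentially self-adjoint on the Schwartz space, and for bounded Borel functions $F$

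$$\overline{P\,F(PVP)\,P}=P\int du\,W(a,u)F(u), \tag{3}$$

where $W$ is a bounded probability density. It is even because $V$ and $-V$ have the same law. Second [10,6],

$$\lim_{u\to\infty}\frac1{u^2}\ln\int_u^\infty ds\,W(a,s)=-\frac1{2\gamma},\qquad \gamma:=\frac{a+1}{a+2}. \tag{4}$$

Wegner's solution, the limit $a\downarrow0$, is

$$W(0,u)=\frac{2\pi^{-3/2}e^{u^2}}{1+\operatorname{erfi}(u)^2}. \tag{5}$$

By Wick's theorem the moment $M_{2j}(a):=\int du\,W(a,u)u^{2j}$ is a sum over $(2j-1)!!$ pairings, each of which is given in closed form in [3]. On the range of $P$, the operator $Pe^{ik\cdot x}P$ is $e^{-l^2k^2/4}$ times a unitary. By (2), each pairing is therefore an average, over standard Gaussian wave vectors, of a quantity of modulus at most one. Hence

$$M_{2j}(a)\le(2j-1)!!. \tag{6}$$

The moments $M_2,\dots,M_{2J}$ determine the coefficients $r_1,\dots,r_J$ in

$$R(z):=\int\frac{W(s)\,ds}{z-is}=\cfrac{1}{z+\cfrac{r_1}{z+\cfrac{r_2}{z+\cdots}}},\qquad \operatorname{Re}z>0. \tag{7}$$

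Equivalently, $R=R_0$ and $R_{n-1}=1/(z+r_nR_n)$. The approximant $R^{(J)}$ of [3] results from replacing $R_J$ by $T(r_J,z)$, where

$$T(\beta,z):=\frac{\sqrt\gamma}{\beta}\;\frac{\int_0^\infty d\xi\;\xi^{\beta/\gamma}\,e^{-\xi^2/2-z\xi/\sqrt\gamma}}{\int_0^\infty d\xi\;\xi^{\beta/\gamma-1}\,e^{-\xi^2/2-z\xi/\sqrt\gamma}} \tag{8}$$

is their ratio of parabolic cylinder functions. The function $W^{(J)}(u):=\pi^{-1}\operatorname{Re}R^{(J)}(0^++iu)$ is a probability density with the same first $2J$ moments as $W$ [3].

Our results are the following three statements.

**(I)** *There are constants $c_0,\kappa>0$, independent of $a$, such that*

$$\phi(t):=\int du\,W(a,u)e^{-itu}\quad\text{obeys}\quad|\phi(t)|\le c_0e^{-\kappa|t|}\quad\text{for all }t\in\mathbb R. \tag{9}$$

*In particular, $W(a,\cdot)$ is analytic in the strip $|\operatorname{Im}u|<\kappa$.*

**(II)** *Let $t_J:=\sqrt J/2$ and*

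$$\widetilde W^{(J)}(a,u):=\int ds\,\frac{\sin[t_J(u-s)]}{\pi(u-s)}\,W^{(J)}(a,s). \tag{10}$$

*Then for all $J\ge1$*

$$\sup_{a,u}\big|\widetilde W^{(J)}(a,u)-W(a,u)\big|\le\frac{c_0}{\pi\kappa}\,e^{-\kappa\sqrt J/2}+\frac{\sqrt J}{\pi}\Big(\frac e8\Big)^J. \tag{11}$$

*With the same error bound,*

$$W(a,u)=\lim_{J\to\infty}\frac1\pi\sum_{j=0}^{J-1}\frac{(-1)^jM_{2j}(a)}{(2j)!}\int_0^{t_J}dt\;t^{2j}\cos(ut). \tag{12}$$

**(III)** *For all $a$ and $u$,*

$$W(a,u)\ge\frac{1-\gamma}{4\sqrt{2\pi\gamma}}\exp\Big[-\frac12\Big(\frac{|u|}{\sqrt\gamma}+\sqrt{\frac8a}\Big)^2\Big]. \tag{13}$$

*Moreover, $W^{(J)}(a,u)\to W(a,u)$ as $J\to\infty$ through a set of integers of natural density one, which may depend on $a$ and $u$.*

Statement (II) follows quickly from (I). Let $\phi^{(J)}$ be the Fourier transform of $W^{(J)}$. It has the same Taylor polynomial of degree $2J-1$ as $\phi$. By (6), for $|t|\le t_J$ both functions differ from this polynomial by at most

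$$M_{2J}\,t^{2J}/(2J)!\le(t^2/2)^J/J!\le(e/8)^J.$$

The filter (10) multiplies $\phi^{(J)}$ by the indicator of $[-t_J,t_J]$. Fourier inversion, with (9) used for $|t|>t_J$, gives (11). Using the polynomial in place of $\phi^{(J)}$ gives (12).

The idea behind (I) is as follows. If the electron is confined to a region of area $|A|$, a complex shift of the potential damps its averaged amplitude by $\exp(-ct^2/|A|)$. The set it actually visits up to time $t$ lies on a curve of length $O(t)$. Given a large number $N$, such a curve is nearly straight in most boxes of side $\rho$, for at least one of finitely many scales $\rho$. It then fits into tubes of total area $O(t\rho/N)$. The resulting damping $\exp(-cNt/\rho)$ outweighs the number $N^{O(t/\rho)}$ of systems of tubes.

Complex shifts of the disorder are a classical tool [8], and changes of measure along coarse-grained paths are familiar from directed polymers [11]. The new step is to select the scale by means of Jones' theorem [12].

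To carry this out, let $\square_p$ be the unit square centred at $p\in\mathbb Z^2$ and $1_p$ its indicator. Put $1_A:=\sum_{p\in A}1_p$ and $P^\perp:=1-P$. Let $\varphi_0$ be the normalized Gaussian state of the lowest level centred at the origin, and let $\chi:=1_0\varphi_0/\|1_0\varphi_0\|$. For finite $A\subset\mathbb Z^2$ with $0\in A$, and $t\ge0$, define

$$G:=PVP-iP^\perp,\qquad G_A:=1_AG1_A,\qquad \Phi_t(A):=\overline{\langle\chi,e^{-itG_A}\chi\rangle}. \tag{14}$$

Set $\Phi_t(A):=0$ if $0\notin A$. The term $-iP^\perp$ absorbs whatever the cutoff scatters out of the Landau level. Throughout the proof of (I) all constants are independent of $a$, and $c$ may change from line to line.

We need only two estimates, with some constant $b\ge1$. The first says that there are random numbers $\mu_p\ge1$ such that, for all $p,q$ and all finite $S\subset\mathbb Z^2$,

$$\|1_pG1_q\|\le\mu_p\,e^{-|p-q|^2/64},\qquad\overline{\prod_{p\in S}\mu_p}\le b^{|S|}. \tag{15}$$

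The second says that for every finite $A$, whatever its shape,

$$|\Phi_t(A)|\le\exp\big(b\eta^2|A|-\eta t\big),\qquad0\le\eta\le\tfrac12. \tag{16}$$

To prove (15) we start from the kernel bound

$$|P(x,x')|\le c\,l^{-2}e^{-|x-x'|^2/5l^2}. \tag{17}$$

For $x\in\square_p$ and $x'\in\square_q$ one has $|x-x'|^2\ge|p-q|^2/2-2$. Since $l\le1$, Schur's test gives $\|1_pP1_q\|\le ce^{-|p-q|^2/16}$, which takes care of $P^\perp$. For $PVP$ we construct non-negative quadratic forms $Z_p(V)$ with

$$\|1_pPVP1_q\|\le cZ_p^{1/2}e^{-|p-q|^2/64},\qquad\overline{Z_p}\le c_1,\qquad\sum_pZ_p(C^{1/2}h)\le c_1\|h\|^2 \tag{18}$$

for all real $h\in L^2(\mathbb R^2)$.

If $l\le\lambda$, take $Z_p:=\sum_{p'}e^{-|p-p'|^2/32}\|V\|^2_{H^2(\square_{p'})}$. The first bound in (18) follows by writing $V=\sum_{p'}1_{p'}V$ and using the Sobolev and Cauchy–Schwarz inequalities. The other two follow from (2), because $\frac12\le\lambda^2\le1$.

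If $l>\lambda$, take

$$Z_p:=\int_{\square_p}d^2x\int d^2x'\,e^{|x-x'|^2/16}\,|(PVP)(x,x')|^2 .$$

The first bound in (18) then holds even for the Hilbert–Schmidt norm. Since now $\frac12<l^2\le1$, (17) gives

$$|P(x,y)P(y,x')|\le c\exp\big(-\tfrac1{10}|x-x'|^2-\tfrac25|y-\tfrac{x+x'}2|^2\big).$$

Together with $\|C\|=2\pi$, this yields $\overline{|(PVP)(x,x')|^2}\le ce^{-|x-x'|^2/5}$ and hence the second bound. By Cauchy–Schwarz it also yields $\sum_pZ_p(V)\le c\|V\|^2$ for $V\in L^2$, and hence the third.

In both cases write $V$ as $C^{1/2}$ applied to white noise. Then $\sum_{p\in S}Z_p$ is the quadratic form, in the noise, of a positive operator $\mathcal Z$ with $\|\mathcal Z\|\le c_1$ and $\operatorname{Tr}\mathcal Z\le c_1|S|$. Therefore

$$\overline{\exp\Big(\sum_{p\in S}Z_p/4c_1\Big)}=\det(1-\mathcal Z/2c_1)^{-1/2}\le e^{|S|/2}.$$

Thus (15) holds with $\mu_p:=c\exp(Z_p/4c_1)$.

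To prove (16), put $s^2:=\langle1_A,C1_A\rangle\le2\pi|A|$, $g:=s^{-1}\int1_AV$ and $f:=s^{-1}C1_A$. Then $g$ is a standard Gaussian variable, independent of $U:=V-gf$. A unit square contains a quarter disc of radius $\frac12$ centred at any of its points. Hence $f\ge(c_2/s)1_A$ with $c_2:=\frac\pi2(1-e^{-1/8})$.

For fixed $U$, the amplitude $\langle\chi,e^{-itG_A}\chi\rangle$ is entire in $g$ and bounded by one for $\operatorname{Im}g\le0$. We move the $g$-integration to the line $\operatorname{Im}g=-y$, with $y:=2\eta s/c_2$. The modulus of the Gaussian weight grows by the factor $e^{y^2/2}\le\exp(4\pi\eta^2|A|/c_2^2)$. On the new line,

$$-\operatorname{Im}G=yPfP+P^\perp\ge2\eta\,(P1_AP+P^\perp1_AP^\perp)\ge\eta1_A .$$

The last step is the inequality $\|1_A\psi\|^2\le2\|1_AP\psi\|^2+2\|1_AP^\perp\psi\|^2$. The amplitude is therefore at most $e^{-\eta t}$ there, and (16) follows.

The cutoff can be removed. By (15), $\sum_p\mu_p(1+|p|)^{-3}$ is almost surely finite, so $G_A\psi\to G\psi$ for Schwartz functions $\psi$ as $A\uparrow\mathbb Z^2$. These functions form a core. The Trotter–Kato theorem, dominated convergence and (3) give

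$$\lim_{A\uparrow\mathbb Z^2}\Phi_t(A)=\|P\chi\|^2\phi(t)+\|P^\perp\chi\|^2e^{-t}. \tag{19}$$

Here $\|P\chi\|^2\ge\|1_0\varphi_0\|^2\ge1-e^{-1/8}$. It thus suffices to show that the left-hand side decays exponentially.

We now resolve the motion according to the set of squares visited. Let $\mathcal S$ be the family of finite subsets of $\mathbb Z^2$ containing $0$. For $S\in\mathcal S$ define $\psi_S(t)\in\operatorname{ran}1_S$ recursively by

$$i\dot\psi_S=G_S\psi_S+\sum_{p\in S\setminus\{0\}}1_pG\,\psi_{S\setminus\{p\}}, \tag{20}$$

with $\psi_{\{0\}}(0)=\chi$ and $\psi_S(0)=0$ otherwise. Summing (20) over $S\subset A$ shows that $\sum_{S\subset A}\psi_S$ solves the Schrödinger equation for $G_A$. Consequently

$$\Phi_t(A)=\sum_{S\subset A}m_t(S),\qquad m_t(S):=\overline{\langle\chi,\psi_S(t)\rangle}. \tag{21}$$

Let $\operatorname{len}S$ be the least number of edges of a connected subgraph of the square lattice containing $S$. We claim that there is a constant $L\ge1$ such that

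$$\sum_{S:\ \operatorname{len}S>Lt}|m_t(S)|\le e^{-t}. \tag{22}$$

Indeed, put

$$\omega:=64eb,\qquad w_S:=\omega^{\operatorname{len}S}\prod_{p\in S\setminus\{0\}}\mu_p^{-1},\qquad v:=\sum_{p\in\mathbb Z^2}\omega^{|p|_1}e^{-|p|^2/64}.$$

For $p\notin S$ and $q\in S$ one has $\operatorname{len}(S\cup\{p\})\le\operatorname{len}S+|p-q|_1$. So (15) gives

$$w_{S\cup\{p\}}\|1_pG\psi_S\|\le w_S\sum_q\omega^{|p-q|_1}e^{-|p-q|^2/64}\,\|1_q\psi_S\| .$$

By Young's inequality, the squares of the left-hand sides sum over $p$ to at most $v^2w_S^2\|\psi_S\|^2$. The terms of the sum in (20) are mutually orthogonal, and $\operatorname{Im}G_S\le0$. For any finite $A\ni0$, the quantity $\mathcal E:=\sum_{S\subset A}w_S^2\|\psi_S\|^2$ therefore obeys $\dot{\mathcal E}\le2v\mathcal E$ and $\mathcal E(0)=1$. Hence $\|\psi_S(t)\|\le e^{vt}/w_S$. Averaging, and using $|S|-1\le\operatorname{len}S$, we get

$$|m_t(S)|\le e^{vt}(64e)^{-\operatorname{len}S}.$$

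A tree with $n$ edges through $0$ is traced out by a walk of $2n$ steps. So at most $16^n2^n$ sets $S\in\mathcal S$ have $\operatorname{len}S=n$, and together they contribute at most $e^{vt}(2e)^{-n}$. This proves (22) with $L:=v+1$. It also shows that the limit (19) equals the absolutely convergent sum $\sum_Sm_t(S)$.

The remaining sets are handled by geometry. The half of Jones' theorem [12] which we need provides an absolute constant $c_*$ such that every compact connected $\Gamma\subset\mathbb R^2$ satisfies

$$\sum_Q\frac{\operatorname{width}(\Gamma\cap3Q)^2}{\operatorname{side}(Q)}\le c_*\operatorname{length}(\Gamma). \tag{23}$$

The sum runs over all dyadic squares, and $3Q$ is the concentric square of triple side. The width of a set is that of the narrowest infinite strip containing it.

The $m_t(S)$ are complex, and (16) controls only the sums (21). We must therefore sort the sets $S$ by means of the functions $e_A$ on $\mathcal S$, where $e_A(S):=1$ if $S\subset A$ and $e_A(S):=0$ otherwise. Here $A\subset\mathbb Z^2$ may be infinite. A finite combination $\sum_i\alpha_ie_{A_i}$ is said to have *weight* $\sum_i|\alpha_i|$ and *area* $\max_i|A_i|$. Since $e_Ae_{A'}=e_{A\cap A'}$, weights are submultiplicative, and the area of a product is at most that of any factor. The key fact is the following.

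*Let $N\ge2$ be a power of two, $k_0:=\lceil c_*N^3\rceil$, $\rho_k:=N^k$ and $\Lambda\ge\rho_{k_0}$. There are combinations $I_1,\dots,I_{k_0}$, taking only the values $0$ and $1$ on $\mathcal S$, with*

$$\operatorname{weight}(I_k)\le N^{412\Lambda/\rho_k},\qquad\operatorname{area}(I_k)\le433\,\Lambda\rho_k/N, \tag{24}$$

*such that every $S$ with $\operatorname{len}S\le\Lambda$ has $I_k(S)=1$ for at least one $k$.*

To construct $I_k$, write $\rho:=\rho_k$, $n:=\Lambda/\rho\ge1$ and $d:=\rho/N\ge1$. Half-open dyadic squares of side $\rho$ will be called boxes, and those of side $d$ cells. A family of boxes is *admissible* if it is the family of boxes met by some $S\in\mathcal S$ with $\operatorname{len}S\le\Lambda$.

Such an $S$ is covered by a lattice walk from $0$ with at most $2\Lambda$ steps. Note the box of the walk after $0,\rho,\dots,\lfloor2n\rfloor\rho$ steps, letting the walk rest once it has ended. This gives one of at most $9^{2n}$ sequences of at most $3n$ boxes. Every box meeting $S$ equals or neighbours one of these. Hence an admissible family has at most $27n$ members, and there are at most $9^{2n}2^{27n}\le2^{34n}$ admissible families.

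Now let $S\in\mathcal S$ be arbitrary and let $Q$ be a box meeting it. Order the $N^2$ cells of $Q$ in four ways, by increasing or decreasing first or second coordinate, with ties broken by a fixed rule. The first cell meeting $S$ in each order is called a *witness*. Among the centres of the four witnesses choose, by a fixed rule, a farthest pair $z_1,z_2$. Draw the line through them, horizontally if $z_1=z_2$. The *tube* of $Q$ is the set of lattice points of $Q$ within distance $5d$ of this line. It has at most $\rho(10\sqrt2\,d+1)\le16\rho d$ points. We call $Q$ *thin* if $S\cap Q$ lies in its tube, and *thick* otherwise.

If $\operatorname{width}(S\cap Q)\le d$, then $Q$ is thin. This is clear if $z_1=z_2$, since then only one cell meets $S$. Otherwise, the centres of the cells of $Q$ meeting $S$ form a set of width at most $(1+\sqrt2)d$ and of diameter at most $\sqrt2\,|z_1-z_2|$. Twice the area of a triangle equals its width times its longest side. Applied to $z_1,z_2$ and any third centre, this shows that the third centre is within $(2+\sqrt2)d$ of the line. Every point of $S\cap Q$ is then within $(2+\sqrt2+1/\sqrt2)d<5d$ of it.

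Define $I_k(S):=1$ if the boxes met by $S$ form an admissible family and at most $n/N$ of them are thick, and $I_k(S):=0$ otherwise. Then $I_k$ is a sum of indicators of mutually exclusive records. A record specifies an admissible family, the four witnesses of each box, and the label thin or thick of each box. There are at most $2^{34n}(2N^8)^{27n}$ records. The indicator of one record is the product of the following factors:

- $e_A$, where $A$ is the union of the boxes;
- $e_{D^c}-e_{(D\cup D')^c}$ for each witness $D'$, where $D$ is the union of the cells preceding it in the relevant order;
- $e_{(Q\setminus\text{tube})^c}$ for each thin box $Q$, and $1-e_{(Q\setminus\text{tube})^c}$ for each thick one.

This product has weight at most $32^{27n}$. The weight of $I_k$ is thus at most $2^{196n}N^{216n}\le N^{412n}$. When the product is multiplied out, every set which occurs lies in the union of the tubes and the thick boxes. This union has at most $27n\cdot16\rho d+(n/N)\rho^2=433\Lambda\rho/N$ points. So (24) holds.

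Finally, suppose that $\operatorname{len}S\le\Lambda$ but $I_k(S)=0$ for all $k\le k_0$. Let $\Gamma$ be a shortest lattice tree containing $S$. For each $k$ there are more than $\Lambda/(N\rho_k)$ thick boxes, and each contributes at least $\rho_k/N^2$ to (23). The sum in (23) then exceeds $k_0\Lambda/N^3\ge c_*\Lambda$. This contradiction proves the key fact.

We can now finish the proof of (I). Fix a power of two $N$ so large that

$$N/(1732\,bL)\ge826L\ln N+1 .$$

Let $t\ge\rho_{k_0}$ and $\Lambda:=Lt$. The function

$$I:=1-\prod_{k=1}^{k_0}(1-I_k)=\sum_{k=1}^{k_0}I_k\prod_{j>k}(1-I_j)$$

takes values in $\{0,1\}$ and equals one whenever $\operatorname{len}S\le Lt$. By (24), its $k$-th term has area at most $433Lt\rho_k/N$. Its weight is at most $N^{413\sum_{j\ge k}\Lambda/\rho_j}\le N^{826Lt/\rho_k}$.

By (21), $\sum_Sm_t(S)e_A(S)=\Phi_t(A)$. For the sets $A$ occurring in the $k$-th term we apply (16) with $\eta:=N/(866\,bL\rho_k)\le\frac12$. This gives $|\Phi_t(A)|\le\exp[-Nt/(1732\,bL\rho_k)]$. By the choice of $N$, the $k$-th term contributes at most $e^{-t/\rho_k}$ in modulus to $\sum_Sm_t(S)I(S)$. Together with (22),

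$$\Big|\sum_Sm_t(S)\Big|\le e^{-t}+k_0\,e^{-t/\rho_{k_0}}. \tag{25}$$

Since $\phi$ is even and $|\phi|\le1$, (19) and (25) prove (9) with $\kappa:=N^{-k_0}$.

We turn to (III). The lower bound is obtained by spectral averaging, in the spirit of the known lattice results [13]. Let $H$ be $PVP$ acting on the range of $P$, and let $H_{mn}$ be its matrix in the angular-momentum basis $\varphi_0,\varphi_1,\dots$. With $s:=l^2k^2/2$ and the Laguerre polynomials $L_n$, one has

$$\langle\varphi_n,e^{ik\cdot x}\varphi_n\rangle=e^{-s}L_n(s),\qquad|\langle\varphi_n,e^{ik\cdot x}\varphi_0\rangle|^2=e^{-2s}s^n/n! .$$

The radial part of the measure in (2) is $(1+a)e^{-as}ds$. Integration and rotational invariance give

$$\overline{H_{00}H_{mn}}=\delta_{mn}\gamma^{n+1},\qquad\overline{|H_{n0}|^2}=\gamma(1-\gamma)^n. \tag{26}$$

Thus $H=H'+gY$, where $g:=H_{00}/\sqrt\gamma$ is a standard Gaussian variable independent of $H'$, and $Y\varphi_n=\gamma^{n+1/2}\varphi_n$. The variable $X:=\gamma^{-1/4}\|Y^{-1/2}H'\varphi_0\|$ satisfies $\overline{X^2}=\sum_{n\ge1}(1+a)^{-n}=1/a$. Hence $X<\sqrt{2/a}$ with probability at least $\frac12$.

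Fix $\zeta$ with $\operatorname{Im}\zeta>0$. Let $\mathcal G:=Y^{1/2}(H'-\zeta)^{-1}Y^{1/2}$ and let $\nu$ be its numerical radius, so that $\|\mathcal G\|\le2\nu$. Then

$$1=\big|\langle\varphi_0,(H'-\zeta)^{-1}(H'-\zeta)\varphi_0\rangle\big|\le\nu\,\big(2X+|\zeta|/\sqrt\gamma\big).$$

Put $g_0:=|\zeta|/\sqrt\gamma+\sqrt{8/a}$. On the event $X<\sqrt{2/a}$ there is therefore a unit vector $\psi$ for which $\alpha:=\langle\psi,\mathcal G\psi\rangle$ obeys $g_0|\alpha|\ge1$. Also $\operatorname{Im}\alpha>0$.

For self-adjoint trace-class $D$ let $\vartheta(D):=\arg\det[1+D(H'-\zeta)^{-1}]$, taken continuous with $\vartheta(0)=0$. The determinant never vanishes, because $H'+D-\zeta$ is invertible. The derivative of $\vartheta$ in the direction $D'$ is $\operatorname{Tr}[D'\operatorname{Im}(H'+D-\zeta)^{-1}]$, so $\vartheta$ is increasing in $D$. Comparing $Y$ with the smaller rank-one operator $Y^{1/2}|\psi\rangle\langle\psi|Y^{1/2}$, we find

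$$\int_{-g_0}^{g_0}dg\,\operatorname{Tr}\big[Y\operatorname{Im}(H'+gY-\zeta)^{-1}\big]=\vartheta(g_0Y)-\vartheta(-g_0Y)\ge\arg\frac{1+g_0\alpha}{1-g_0\alpha}\ge\frac\pi2 .$$

Averaging and using (3) gives

$$\operatorname{Tr}Y\cdot\operatorname{Im}\int\frac{W(s)\,ds}{s-\zeta}\ge\frac\pi4\,\frac{e^{-g_0^2/2}}{\sqrt{2\pi}} .$$

Here $\operatorname{Tr}Y=\sqrt\gamma/(1-\gamma)$. Since $W$ is continuous by (I), the limit $\zeta\to u$ yields (13).

For the convergence statement we combine an extremal problem, as in the work of Máté, Nevai and Totik [14], with the hyperbolic geometry of continued fractions, used for Weyl functions in [15]. Fix $a$ and $u$; constants may now depend on both. Let $p_n$ be the orthonormal polynomials of $W$, so that $sp_n=\sqrt{r_{n+1}}\,p_{n+1}+\sqrt{r_n}\,p_{n-1}$ with $r_0:=0$. For a polynomial $\Pi$ put

$$\mathcal I(\Pi):=\lim_{\epsilon\downarrow0}\int\frac{\Pi(s)W(s)\,ds}{\epsilon+i(u-s)},\qquad y_n:=(-i)^n\,\mathcal I(p_n).$$

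The limit exists by (I). The recurrence for $p_n$ becomes

$$iu\,y_n+\sqrt{r_{n+1}}\,y_{n+1}=\sqrt{r_n}\,y_{n-1}+\delta_{n0}.$$

Multiplying by $y_n^*$ and taking real parts shows that $\sqrt{r_n}\operatorname{Re}(y_ny_{n-1}^*)=\operatorname{Re}y_0=\pi W(u)$ for all $n\ge1$. This is positive by (13). The same recurrence shows that $y_n/y_{n-1}=\sqrt{r_n}\,R_n(iu)$. Let $d_n$ be the hyperbolic distance from this point of the right half-plane to $1$. For a point $z$ that distance is given by $\cosh d=(|z|^2+1)/(2\operatorname{Re}z)$. Hence

$$\tfrac12\big(|y_n|^2+|y_{n-1}|^2\big)=\pi W(u)\,\frac{\cosh d_n}{\sqrt{r_n}}. \tag{27}$$

We claim that, as $J\to\infty$,

$$\sum_{n=0}^J|y_n|^2\le(1+o(1))\,2\pi W(u)\sqrt{J/\gamma}. \tag{28}$$

The left-hand side is the maximum of $|\mathcal I(\Pi)|^2$ over complex polynomials of degree at most $J$ with $\int|\Pi|^2W=1$. All estimates below are uniform in such $\Pi$.

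Take $0<\gamma''<\gamma'<\gamma$. By (13), the function $h(s):=\Pi(s)e^{-s^2/4\gamma'}$ has $L^2$-norm at most $c$. It is a combination of the first $J+1$ eigenfunctions of a harmonic oscillator. Expressing $d/ds$ by ladder operators gives $\|h^{(k)}\|\le c\,[(J+k)/\gamma']^{k/2}$.

Let $\theta$ be smooth and compactly supported, with $0\le\theta\le1$ and $\theta(u)=1$. Put $F:=\theta\,\Pi\sqrt W$, so that $\|F\|\le1$. By (I) and (13), $F$ is $h$ times a fixed smooth function of compact support. For each fixed $k\ge1$, Leibniz' rule gives $\|F^{(k)}\|\le(c+o(1))(J/\gamma')^{k/2}$, with $c$ independent of $k$.

The function $[\sqrt{W(s)}-\theta(s)\sqrt{W(u)}]/(u-s)$ is square integrable. With $\hat F(t):=\int ds\,F(s)e^{its}$, it follows that

$$\mathcal I(\Pi)=\sqrt{W(u)}\int_0^\infty dt\,e^{-itu}\hat F(t)+O(1).$$

We split this integral at $\Omega:=\sqrt{J/\gamma''}$. By Cauchy–Schwarz and Plancherel, its modulus is at most

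$$\sqrt{2\pi\Omega}\,\big[1+(c+o(1))(\gamma''/\gamma')^{k/2}\big].$$

Letting $J\to\infty$, then $k\to\infty$, and finally $\gamma''\uparrow\gamma$ proves (28).

Next write $r_n=:\gamma n\,e^{-2\tau_n}$. The product $r_1\cdots r_n$ is the minimum of $\int|\Pi|^2W$ over monic polynomials of degree $n$. For any $\gamma_+>\gamma$ we test this with the rescaled Hermite polynomial $\gamma_+^{n/2}\mathrm{He}_n(s/\sqrt{\gamma_+})$. Cramér's inequality $\mathrm{He}_n(s)^2\le c\,n!\,e^{s^2/2}$ [16] and (4) give $r_1\cdots r_n\le c(\gamma_+)\,\gamma_+^n\,n!$. Hence $\liminf n^{-1}(\tau_1+\dots+\tau_n)\ge0$. Summation by parts then gives $\sum_{n\le J}\tau_n/\sqrt n\ge-o(\sqrt J)$.

Combining this with (27), (28) and $\sum_{n\le J}n^{-1/2}=2\sqrt J+O(1)$, we obtain

$$\sum_{n=1}^J\frac{e^{\tau_n}(\cosh d_n-1)+(e^{\tau_n}-1-\tau_n)}{\sqrt n}\le o(\sqrt J). \tag{29}$$

Both terms of the numerator are non-negative, so its Cesàro mean tends to zero. Thus $\tau_J\to0$ and $d_J\to0$ along a set of $J$ of density one. Along this set $r_J\to\infty$ and $\sqrt{r_J}\,R_J(iu)\to1$.

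The terminator has the same limit. Under the probability density proportional to $\xi^{\beta/\gamma-1}e^{-\xi^2/2}$ on $\xi>0$, the variable $\xi-\sqrt{\beta/\gamma}$ has second moment at most $2$. As $\beta\to\infty$ it converges in law to a Gaussian, whose characteristic function has no zeros. So (8) gives $\sqrt\beta\,T(\beta,iu)\to1$.

The hyperbolic distance between $T(r_J,iu)$ and $R_J(iu)$ therefore tends to zero along our set. Each map $z\mapsto1/(iu+r_nz)$ is an isometry of the right half-plane. Hence that distance equals the distance between $R^{(J)}(iu)$ and the fixed point $R(iu)$. It follows that $R^{(J)}(iu)\to R(iu)$, and taking real parts completes the proof of (III).

The argument leading from (15) and (16) to (25) used nothing else about the model except $\operatorname{Im}G\le0$, and it has two immediate further applications. First, the projector onto any Landau level obeys (17). With $\varphi_0$ proportional to $P(\cdot,0)$, statement (I) therefore holds for every level, with constants depending on the level only. Second, let $G$ be the Anderson Hamiltonian on $\ell^2(\mathbb Z^2)$ with independent, identically distributed Gaussian site energies $V_p$ of any positive variance, and let $\chi$ be the state at the origin. Then (15) holds with $\mu_p=c(1+|V_p|)$, and (16) follows by shifting each $V_p$, $p\in A$, by $-i\eta$. The density of states of this model is thus analytic in a strip at every disorder strength. This does not rely on the pure-point spectrum recently announced for uniformly distributed site energies [17].

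The exponential form of (9) cannot be improved uniformly in $a$. If (9) held for every $\kappa$, the limit (5) would be entire, whereas its denominator has complex zeros by Picard's theorem. The value of $\kappa$ delivered by our proof is, however, extremely small, so (11) does not certify the accuracy observed in [3] at $J=9$. We have also not excluded exceptional orders, of density zero, for the unfiltered approximants. For the filtered approximants (10) and for the formula (12) there are no exceptions: they converge to the true density of states faster than any power of $1/J$, uniformly in the energy and in the correlation length.

---

[1] T. Ando, A. B. Fowler, and F. Stern, Rev. Mod. Phys. **54**, 437 (1982); B. Huckestein, Rev. Mod. Phys. **67**, 357 (1995).

[2] F. Wegner, Z. Phys. B **51**, 279 (1983); see also E. Brézin, D. J. Gross, and C. Itzykson, Nucl. Phys. B **235**, 24 (1984); A. Klein and J. F. Perez, Nucl. Phys. B **251**, 199 (1985).

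[3] M. Böhm, K. Broderix, and H. Leschke, arXiv:cond-mat/9508146.

[4] L. Spies, W. Apel, and B. Kramer, arXiv:cond-mat/9610043.

[5] T. Champel, S. Florens, and M. E. Raikh, arXiv:1012.3128. For related random potentials see W.-M. Wang, Commun. Math. Phys. **172**, 401 (1995); Commun. Partial Differ. Equ. **25**, 601 (2000).

[6] T. Hupfer, H. Leschke, and S. Warzel, J. Math. Phys. **42**, 5626 (2001); arXiv:math-ph/0011010.

[7] G. Pinna, O. Lunt, and C. von Keyserlingk, arXiv:2505.00089.

[8] J. T. Edwards and D. J. Thouless, J. Phys. C **4**, 453 (1971); F. Constantinescu, J. Fröhlich, and T. Spencer, J. Stat. Phys. **34**, 571 (1984); M. Kaminaga, M. Krishna, and S. Nakamura, arXiv:1205.0077.

[9] A. Bovier, M. Campanino, A. Klein, and J. F. Perez, Commun. Math. Phys. **114**, 439 (1988); D. R. Dolai, M. Krishna, and A. Mallick, arXiv:1904.11854; M. Disertori, L. Fresta, and L. Schonlau, arXiv:2611.30529.

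[10] K. Broderix, N. Heldt, and H. Leschke, J. Phys. A **24**, L825 (1991).

[11] H. Lacoin, Commun. Math. Phys. **294**, 471 (2010).

[12] P. W. Jones, Invent. Math. **102**, 1 (1990); see also K. Okikiolu, J. London Math. Soc. **46**, 336 (1992).

[13] F. Wegner, Z. Phys. B **44**, 9 (1981); P. D. Hislop and P. Müller, Proc. Amer. Math. Soc. **136**, 2887 (2008).

[14] A. Máté, P. Nevai, and V. Totik, Ann. of Math. **134**, 433 (1991).

[15] S. V. Breimesser and D. B. Pearson, Math. Phys. Anal. Geom. **3**, 385 (2000).

[16] M. Abramowitz and I. A. Stegun (eds.), *Handbook of Mathematical Functions* (Dover, New York, 1965), Eq. 22.14.17.

[17] OpenAI, *Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder*, preprint (2026), github.com/openai/math.
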